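\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage[british]{babel}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\numberwithin{theorem}{section}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb N}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathcal T}
\newcommand{\K}{\mathcal K}
\newcommand{\ztwo}{\mathsf{Z}_2}
\newcommand{\act}{\operatorname{act}}

\title{A tree theorem beyond second order arithmetic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Kruskal's theorem to finite trees with local definitions. In such a tree, a vertex can give names to subtrees with parameters, and leaves can refer to these names. Under a parity condition on the names, every infinite sequence of trees contains one that embeds into a later one. We show that this theorem is unprovable in full second order arithmetic~$\mathsf Z_2$, and hence in set theory without the power set axiom. The same holds for a finite form. By comparison, the Kruskal-Friedman theorem for arbitrary ordinal labels follows from $\Pi^1_1$-transfinite recursion. We also exhibit an increasing sequence of suborders whose maximal order types converge to the proof theoretic ordinal of~$\mathsf Z_2$. The proofs use neither ordinal notations nor cut elimination.
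\end{abstract}

\keywords{Kruskal's theorem, gap condition, well quasi order, variable binding, second order arithmetic, independence, proof theoretic ordinal}
\subjclass[2020]{03B30, 06A07, 03F15, 03F35, 03B40}

\maketitle

\section{Introduction}

We start by stating our tree theorem in full. Fix a quasi order~$Q$ of labels and an infinite supply of variables. Terms and abstractions are generated by the following clauses, in which any list may be empty:
\begin{itemize}
\item For variables $x$ and $\vec u=u_0,\ldots,u_{k-1}$ we have a term $x(\vec u)$, called a \emph{leaf} with arguments~$\vec u$.
\item For a term~$r$ and distinct variables~$\vec z$ we have an abstraction $\lambda\vec z.\,r$ with \emph{parameters}~$\vec z$.
\item For $q\in Q$, distinct variables $y_i$, abstractions $a_i$ and terms $t_j$ we have a term
\begin{equation*}
q[\,y_0:=a_0,\ldots,y_{k-1}:=a_{k-1}\mid t_0,\ldots,t_{m-1}\,],
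\end{equation*}
called a \emph{block} with \emph{definitions}~$a_i$ and \emph{bodies}~$t_j$.
\end{itemize}
The parameters~$\vec z$ are bound in~$r$. The variables $\vec y$ are bound in the bodies but not in the definitions. The \emph{children} of the displayed block are the abstractions $a_i$ and~$\lambda\vec y.\,t_j$. We identify terms that differ only in the names of bound variables. So a closed term is a finite ordered tree whose leaves carry pointers to their ancestors.

A term is \emph{bipartite} if its variables can be given two colours in such a way that the arguments of any variable, and the parameters of its definition, have the colour opposite to that of the variable. It is \emph{$n$-stratified} if its variables can be given levels in $\{0,\ldots,n\}$ such that these arguments and parameters lie exactly one level below the variable. Stratified terms are clearly bipartite. Let $\T(Q)$ be the set of closed bipartite terms, and let $\T_n\subseteq\T(\N)$ consist of the closed $n$-stratified terms with labels at most~$n$. Here $\N$ carries its usual order.

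As in Kruskal's theorem, an embedding of $s$ into~$t$ will either match the roots and send children into different children, or it will skip the root of~$t$. What is new is the condition for sending a leaf $x(\vec u)$ to a leaf $y(\vec v)$. We allow this when $y$ is bound strictly inside the image of the binder of~$x$. When $x$ and $y$ are defined in blocks that have been matched, we compare their definitions, with $\vec u$ and $\vec v$ standing in for the parameters. To make this precise, we record statements of the form `$x$ lies below~$y$ provided that certain arguments of $x$ lie below certain arguments of~$y$'.

Let $\D$ be the smallest set that has all finite subsets of $\N\times\N\times\D$ as elements. A \emph{link} from a set $\Gamma$ to a set~$\Delta$ is a triple $(x,y,\delta)\in\Gamma\times\Delta\times\D$. So the proviso~$\delta$ is a finite set of links between argument positions. Given a set~$M$ of links from $\Gamma$ to~$\Delta$ and lists $\vec u$ in~$\Gamma$ and $\vec v$ in~$\Delta$, put
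\begin{equation*}
M[\vec u,\vec v]:=\{(i,j,\delta)\in\N\times\N\times\D\,|\,j\geq|\vec v|\text{ or }(i<|\vec u|\text{ and }(u_i,v_j,\delta)\in M)\}.
\end{equation*}
Thus an argument that is missing on the right counts as large. For lists $\vec x$ and $\vec y$ of new variables and a set $P\subseteq\N\times\N\times\D$, we define a set of links from $\Gamma\cup\vec x$ to $\Delta\cup\vec y$ by
\begin{equation*}
M\oplus P:=M\,\cup\,(\Gamma\times\vec y\times\D)\,\cup\,\{(x_i,y_j,\delta)\,|\,(i,j,\delta)\in P,\ i<|\vec x|,\ j<|\vec y|\}.
\end{equation*}

\begin{definition}\label{def:order}
Let $M$ be a set of links from $\Gamma$ to~$\Delta$, and let $s$ and $t$ be terms with free variables in $\Gamma$ and~$\Delta$, respectively. We define $s\leq_M t$ by recursion on~$t$. In doing so, we write $\lambda\vec x.\,s\leq^P_M\lambda\vec y.\,t$ for $s\leq_{M\oplus P}t$, and we view a term as an abstraction without parameters. The relation $s\leq_Mt$ holds in the following cases:
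\begin{enumerate}[label=(\roman*)]
\item We have $s=x(\vec u)$ and $t=y(\vec v)$, and $(x,y,\delta)\in M$ for some $\delta\subseteq M[\vec u,\vec v]$.
\item We have $s=p[\vec x:=\vec a\mid\vec s\,]$ and $t=q[\vec y:=\vec b\mid\vec t\,]$ with $p\leq_Qq$. Furthermore, for
\begin{equation*}
P:=\{(i,j,\delta)\,|\,\delta\in\D\text{ and }a_i\leq_M^\delta b_j\}
\end{equation*}
there are strictly increasing maps $\alpha$ and $\beta$ on indices such that each $i<|\vec a|$ admits a link $(i,\alpha(i),\delta)\in P$, while each $i<|\vec s\,|$ satisfies $s_i\leq_{M\oplus P}t_{\beta(i)}$.
\item The term $t$ is a block, and we have $s\leq^\emptyset_Mb$ for some child~$b$ of~$t$.
\end{enumerate}
For closed terms, $s\leq t$ stands for $s\leq_\emptyset t$.
\end{definition}

On terms without variables, this is Kruskal's order on labelled ordered trees. Definitions without parameters act like a gap condition. Indeed, a subtree that has been moved into a definition can be entered from the defining block, but clause~(iii) cannot enter it from the leaves that refer to it.

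A finite or infinite sequence $t_0,t_1,\ldots$ is \emph{bad} for a relation~$\leq$ if there are no $i<j$ with $t_i\leq t_j$. A quasi order without infinite bad sequences is a well quasi order. The following will be proved in~$\mathsf{ZFC}$.

\begin{theorem}[Tree theorem with local definitions]\label{thm:tree}
If $Q$ is a well quasi order, then so is $\T(Q)$.
\end{theorem}

The restriction to bipartite terms cannot be dropped (Proposition~\ref{prop:counter}).

Our interest in this theorem comes from its logical strength. H.~Friedman has shown that Kruskal's theorem~\cite{kruskal} is unprovable in $\mathsf{ATR}_0$, and that its extension by a gap condition is unprovable in $\Pi^1_1\text{-}\mathsf{CA}_0$ (see~\cite{simpson85}). The second result carries over to the graph minor theorem~\cite{frs}, for which an upper bound not far above $\Pi^1_1\text{-}\mathsf{CA}_0$ is given in~\cite{kr}. I.~K\v{r}\'{i}\v{z}~\cite{kriz} has extended the gap condition to arbitrary ordinal labels. Building on work with M.~Rathjen and A.~Weiermann~\cite{frw}, A.~Freund~\cite{freund} has shown that even the uniform version of this Kruskal-Friedman theorem, which covers all recursive data types, is equivalent to $\Pi^1_1$-transfinite recursion. So these theorems use a small part of second order arithmetic~$\ztwo$, the theory with the full comprehension scheme (see~\cite{simpson09}). One reaches $\Pi^1_2$-comprehension with the minimal bad array lemma~\cite{fps}, but this is a statement about infinite objects.

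Statements about finite objects that are independent of~$\ztwo$ are known in other areas. Examples are J.-Y.~Girard's normalization theorem for System~F~\cite{girard72} and Friedman's Ramsey-type results~\cite{friedman98}. Work on the ordinal analysis of~$\ztwo$ has been presented by T.~Arai~\cite{arai} and H.~Towsner~\cite{towsner1}. We are not aware of a published theorem in the style of Kruskal that is known to transcend~$\ztwo$, or even $\Pi^1_2\text{-}\mathsf{CA}_0$. Our main result shows that Theorem~\ref{thm:tree} does, and that the stratified terms exhaust $\ztwo$ exactly. We write $\sigma\sqsubset\tau$ when $\sigma$ is a proper initial segment of~$\tau$.

\begin{theorem}\label{thm:main}
\begin{enumerate}[label=(\alph*)]
\item For each~$n$, the theory $\ztwo$ proves that $\T_n$ is a well quasi order.
\item Let $S\subseteq\N^{<\omega}$ be a primitive recursive tree. If $\ztwo$ proves that $S$ has no infinite path, then there are an~$n$ and a primitive recursive map $\rho:S\to\T_n$ such that $\sigma\sqsubset\tau$ entails $\rho(\sigma)\not\leq\rho(\tau)$.
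\end{enumerate}
\end{theorem}

Write $o(X)$ for the rank of the tree of finite bad sequences in a well quasi order~$X$, which equals its maximal order type~\cite{djp,kt}. The proof theoretic ordinal $|\ztwo|$ is the supremum of the order types of the primitive recursive well orders whose well foundedness is provable in~$\ztwo$.

\begin{corollary}\label{cor:ordinal}
We have $|\ztwo|=\sup_{n}o(\T_n)$.
\end{corollary}

Let $\|t\|$ be the size of a term with labels in~$\N$, where a block with label~$q$ counts $q+1$ and each occurrence of a variable (binding or not) counts~$1$. There are finitely many closed terms of each size.

\begin{corollary}\label{cor:unprov}
The following statements are true but unprovable in~$\ztwo$:
\begin{enumerate}[label=(\roman*)]
\item The order $\T(\N)$ is a well quasi order.
\item For each $c$ there is a $K$ such that any sequence $t_0,\ldots,t_K$ in $\T(\N)$ with $\|t_i\|\leq c\cdot(i+1)$ contains terms $t_i\leq t_j$ with $i<j$.
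\end{enumerate}
\end{corollary}

Statement~(i) is $\Pi^1_1$ and statement~(ii) is~$\Pi^0_2$. It is well known that $\mathsf{ZFC}$ without the power set axiom proves the same $\Pi^1_1$-sentences as~$\ztwo$ (see~\cite[Chapter~VII]{simpson09}). In this sense, any proof of these statements about finite trees requires uncountable sets. We do not determine the exact strength of~(i) or the value of~$o(\T(\N))$.

Let us outline the proofs and name the ideas on which they draw. Links are borrowed from the graph models of the lambda calculus~\cite{engeler}. Embeddings between lambda terms have also been studied by K.~Asada and N.~Kobayashi~\cite{ak}, but their relation compares the functions that terms denote, and it is different from ours. In Section~\ref{sect:wqo} we prove Theorems~\ref{thm:tree} and~\ref{thm:main}(a) by a version of C.~Nash-Williams's minimal bad sequence argument~\cite{nw}, in which one minimizes over all `good' extensions of the set of free variables. For stratified terms, the good sets are close relatives of Girard's dilators and ptykes~\cite{girard81,gr} and of the dilators on partial orders from~\cite{frw}. For bipartite terms, they are obtained as a fixed point, as in the normalization proofs of~\cite{bb,mendler}.

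Theorem~\ref{thm:main}(b) is proved in two steps. In Section~\ref{sect:herbrand} we consider oracles that claim to decide formulas of second order arithmetic. Each claim is accompanied by free variables that certify it, and contradictory claims yield a bad sequence of leaves. Herbrand's theorem shows that a proof in~$\ztwo$ refutes finitely many oracles, much as in the epsilon substitution method (cf.~\cite{avigad}). In Section~\ref{sect:collapse} we eliminate the oracles one at a time, by turning their free variables into local definitions. The certificate for the claim that a formula has no witness is defined by trying out each finite approximation to a witness. This is in the spirit of W.~Buchholz's $\Omega$-rule~\cite{buchholz} and of Towsner's higher order version~\cite{towsner1}, whose ordinal notations involve variable binding as well~\cite{towsner2}. The order in which the attempts are made is suggested by A.~Marcone's work on leftmost paths~\cite{marcone}.

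\section{Basic properties of the embedding relation}

This section collects elementary facts about Definition~\ref{def:order}. No assumption on colours is needed for them.

\begin{lemma}\label{lem:basic}
Let $M$ be a set of links from $\Gamma$ to~$\Delta$.
\begin{enumerate}[label=(\alph*)]
\item For any maps $\varphi:\Gamma'\to\Gamma$ and $\psi:\Delta'\to\Delta$, let $M'$ consist of the links $(x,y,\delta)$ with $(\varphi(x),\psi(y),\delta)\in M$. Then $s\leq_{M'}t$ is equivalent to $\varphi(s)\leq_M\psi(t)$, where the maps act on free variables. In particular, only links between the free variables of two terms affect their comparison.
\item If we have $s\leq_Mt$ and $M\subseteq M'$, then we get $s\leq_{M'}t$.
\item If we have $s\leq_Mt$, then $s\leq_{M_0}t$ holds for some finite $M_0\subseteq M$. Hence $a\leq^P_Mb$ entails $a\leq_M^\delta b$ for some finite~$\delta\subseteq P$.
\end{enumerate}
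\end{lemma}
\begin{proof}
Each part is shown by induction on~$t$. For~(a), observe that we have $M'[\vec u,\vec v]=M[\varphi(\vec u),\psi(\vec v)]$, and that $M'\oplus P$ is the preimage of $M\oplus P$ when the maps are extended by the identity on new variables. For~(b), note that $M$ occurs only positively in the clauses. For~(c), a comparison by clause~(ii) involves finitely many comparisons of bodies. Inductively, these use finitely many links from $M$ and~$P$. Each link from~$P$ relies on a finite part of~$M$ in turn.
\end{proof}

The proof of~(c) shows that any inequality has a finite derivation. So for $Q=\N$, the relation $\leq$ on closed terms is~$\Sigma^0_1$.

\begin{lemma}\label{lem:trans}
The relation $\leq$ on closed terms is transitive.
\end{lemma}
\begin{proof}
For sets of links, and in particular for elements of~$\D$, recursively define
\begin{equation*}
M\circ M':=\{(x,z,\delta\circ\delta')\,|\,(x,y,\delta)\in M\text{ and }(y,z,\delta')\in M'\text{ for some }y\}.
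\end{equation*}
Since $M\oplus P$ has no links from new variables to old ones, we get
\begin{equation}\label{eq:comp}
(M\oplus P)\circ(M'\oplus P')\subseteq(M\circ M')\oplus(P\circ P').
\end{equation}
We use induction on~$t$ to show that $r\leq_Ms$ and $s\leq_{M'}t$ entail $r\leq_{M\circ M'}t$. By~\eqref{eq:comp}, the induction hypothesis says that $a\leq_M^Pb$ and $b\leq_{M'}^{P'}b'$ entail $a\leq_{M\circ M'}^{P\circ P'}b'$ whenever $b'$ is a child of~$t$.

If $s\leq_{M'}t$ holds by~(iii), this yields the claim at once. If it holds by~(i), then $s$ is a leaf, so that $r\leq_Ms$ holds by~(i) as well. Here it suffices to note
\begin{equation*}
M[\vec u,\vec v]\circ M'[\vec v,\vec w]\subseteq(M\circ M')[\vec u,\vec w].
\end{equation*}
Now assume that $s\leq_{M'}t$ holds by~(ii). Each child~$b$ of~$s$ then satisfies $b\leq_{M'}^{P'}b'$ for some~$P'$ and some child~$b'$ of~$t$. So if $r\leq_Ms$ holds by~(iii), we get $r\leq_{M\circ M'}t$ by the same clause. If it holds by~(ii), let $P,P'$ and $P''$ be the sets that clause~(ii) associates with $(r,s)$, $(s,t)$ and $(r,t)$. The induction hypothesis gives $P\circ P'\subseteq P''$. It also shows that the composed maps on indices witness $r\leq_{M\circ M'}t$.
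\end{proof}

In the rest of this section we take $Q=\N$. Let us write $q\langle t_0,\ldots,t_{m-1}\rangle$ for a block without definitions, and $\underline k:=0\langle0\langle\rangle,\ldots,0\langle\rangle\rangle$ for the \emph{numeral} with $k$ bodies.

\begin{lemma}\label{lem:labels}
\begin{enumerate}[label=(\alph*)]
\item If $s\leq_Mt$ holds for a block $s$ with label~$q$, then $t$ contains a label $q'\geq q$. In particular, $t$ is no leaf.
\item If $q$ exceeds all labels in the~$t_i$, then $q\langle s_0,\ldots,s_{m-1}\rangle\leq_Mq\langle t_0,\ldots,t_{m-1}\rangle$ entails $s_i\leq_Mt_i$ for all~$i<m$.
\item From $\underline k\leq_M\underline l$ we get $k\leq l$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part~(a) is an induction on~$t$. It excludes clause~(iii) in the situation of~(b), where $\beta$ must be the identity. In~(c), clause~(ii) yields $k\leq l$, while clause~(iii) yields $\underline k\leq_M0\langle\rangle$ and thus~$k=0$.
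\end{proof}

The next result explains why Theorem~\ref{thm:tree} involves colours.

\begin{proposition}\label{prop:counter}
There is an infinite bad sequence of closed terms with labels $0$ and~$1$.
\end{proposition}
\begin{proof}
Put $a_0:=0\langle\rangle$ and $a_{k+1}:=\lambda z_k\ldots z_0.\,z_k(z_{k-1},\ldots,z_0)$, as well as
\begin{equation*}
r_k:=y_k(y_{k-1},\ldots,y_0)\quad\text{and}\quad t_n:=1[\,y_0:=a_0,\ldots,y_n:=a_n\mid r_n\,].
\end{equation*}
Assume $t_m\leq t_n$ with $m<n$. This must hold by clause~(ii), so that we get $r_m\leq_Pr_n$ for the set~$P$ from that clause (with $i$ identified with~$y_i$). By Lemma~\ref{lem:basic}, any inequality $r_{k+1}\leq_Pr_{l+1}$ entails $r_k\leq_Pr_l$. We thus obtain $r_0\leq_Pr_{n-m}$ and hence $a_0\leq^\delta_\emptyset a_{n-m}$ for some~$\delta$. But this puts a block below a leaf.
\end{proof}

\section{Minimal bad sequences over growing sets of variables}\label{sect:wqo}

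We now prove Theorems~\ref{thm:tree} and~\ref{thm:main}(a), by a single argument. In this section, `bad sequence' means an infinite one. We use two standard facts about binary relations that need not be transitive. First, if finitely many relations on a set have no bad sequence, then neither does their intersection, by Ramsey's theorem. Secondly, if a relation has no bad sequence, then neither does the induced relation on finite lists, where entries are compared along a strictly increasing map. This is Higman's lemma~\cite{higman}, whose proof in~\cite{nw} does not rely on transitivity.

\begin{definition}\label{def:linked}
A \emph{linked set} is a countable set~$X$ with a set of links from $X$ to~$X$, which we also denote by~$X$. For linked sets $X$ and~$Z$, let $X(Z)$ consist of all expressions $x(\vec z)$ with $x\in X$ and $\vec z$ in~$Z$, and put
\begin{equation*}
x(\vec z)\leq x'(\vec z\,')\quad:\Leftrightarrow\quad(x,x',\delta)\in X\text{ for some }\delta\subseteq Z[\vec z,\vec z\,'].
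\end{equation*}
For a class $\K$ of linked sets, $\K^\perp$ is the class of all~$X$ such that $X(Z)$ has no bad sequence for any $Z\in\K$. The sum $X_0\oplus X_1\oplus\ldots$ of finitely or infinitely many linked sets is their disjoint union, to which we add all links from $X_i$ to~$X_j$ for~$i<j$.
\end{definition}

\begin{lemma}\label{lem:sums}
Each class $\K^\perp$ contains the empty set and the one point set $\{\infty\}$ with all links. It is closed under isomorphisms and sums.
\end{lemma}
\begin{proof}
Only the claim about sums needs an argument. Let $X$ be a sum of sets in~$\K^\perp$, and consider a bad sequence of elements $x_i(\vec z_i)$ of $X(Z)$ with $Z\in\K$. We have $(x,x',\emptyset)\in X$ when $x$ lies in an earlier summand than~$x'$. So the index of the summand that contains~$x_i$ cannot increase, and it is eventually constant. This contradicts the assumption on that summand.
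\end{proof}

We fix a finite set of colours. Each colour $c$ comes with a class~$\K_c$ and with the colour $c^-$ of its arguments and parameters, such that we have
\begin{equation}\label{eq:classes}
\K_c=(\K_{c^-})^\perp.
\end{equation}
In the stratified case, the colours are the levels $0,\ldots,n$. We put $c^-=c-1$ and $\K_{-1}=\{\emptyset\}$, and we read~\eqref{eq:classes} as a recursive definition. No variable has level~$-1$. In the bipartite case, the colours are $0$ and~$1$ with $c^-=1-c$. Here we note that $\K\mapsto\K^\perp$ reverses inclusions. So $\K\mapsto(\K^\perp)^\perp$ is a monotone operator on the sets of linked subsets of~$\N$. By the Knaster-Tarski theorem it has a fixed point~$\K_0$. We obtain~\eqref{eq:classes} with $\K_1:=\K_0^\perp$.

A linked set $X$ with coloured elements is called \emph{good} if the subset $X_c$ of each colour~$c$ lies in~$\K_c$. Sums of good sets are good, by the previous lemma. A \emph{term over}~$X$ is a correctly coloured term with free variables in~$X$. Such terms are compared by~$\leq_X$.

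\begin{theorem}\label{thm:mbs}
If $Q$ is a well quasi order, then there is no bad sequence of closed correctly coloured terms.
\end{theorem}
\begin{proof}
Assume that there is one. A list $(Y_0,t_0),\ldots,(Y_{k-1},t_{k-1})$ is called extendible if each $Y_i$ is good, each $t_i$ is a term over $Y_0\oplus\ldots\oplus Y_i$, and there is a good~$Y$ such that $t_0,\ldots,t_{k-1}$ begins a bad sequence of terms over $Y_0\oplus\ldots\oplus Y_{k-1}\oplus Y$. The empty list is extendible, and any extendible list can be prolonged. We recursively choose $(Y_k,t_k)$ such that the list stays extendible and the total number of blocks and leaves in~$t_k$ is minimal. Then $X:=Y_0\oplus Y_1\oplus\ldots$ is good, and $t_0,t_1,\ldots$ is bad for~$\leq_X$.

Given a good set~$Z$, a \emph{$Z$-instance} is a term over $X\oplus Z$ that arises from a child $\lambda\vec z.\,r$ of some~$t_k$ when we replace the variables~$\vec z$ in~$r$ by elements of~$Z$ of the same colours. We claim the following:
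\begin{equation}\tag{$\star$}\label{eq:star}
\text{For good $Z$, no sequence of $Z$-instances is bad for $\leq_{X\oplus Z}$.}
\end{equation}
Assume that $r_0,r_1,\ldots$ is such a sequence, where $r_i$ comes from a child~$b_i$ of~$t_{k(i)}$. After dropping finitely many terms, we may assume that $k:=k(0)$ is the least value~$k(i)$. Consider the sequence
\begin{equation*}
t_0,\ldots,t_{k-1},r_0,r_1,\ldots
\end{equation*}
of terms over $X\oplus Z$. Since $X\oplus Z$ contains all links from $X$ to~$Z$, an inequality $t_l\leq_{X\oplus Z}r_i$ with $l<k$ would yield $t_l\leq^\emptyset_Xb_i$, by Lemma~\ref{lem:basic}(a). Clause~(iii) would then give $t_l\leq_Xt_{k(i)}$, which is false. So the displayed sequence is bad. Now the set $Y':=(Y_k\oplus Y_{k+1}\oplus\ldots)\oplus Z$ is good. Hence we could have chosen $(Y',r_0)$ at the place of $(Y_k,t_k)$. This contradicts minimality and proves~\eqref{eq:star}.

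Let $A$ be the set of definitions at the roots of the terms~$t_k$. We regard different occurrences as different elements, and we give each the colour of the variable that it defines. To obtain a linked set, declare that $(a,b,\delta)\in A$ means $a\leq_X^\delta b$.

Let us show that $A$ is good. Consider a colour~$c$, a set $Z\in\K_{c^-}$ and a sequence of elements $a_i(\vec z_i)$ of $A_c(Z)$. Give colour $c^-$ to all elements of $Z':=Z\oplus\{\infty\}$, which makes $Z'$ good. (For level~$0$ there are no parameters, and we take $Z'=\emptyset$.) Form a $Z'$-instance $r_i$ of~$a_i$ by inserting $\vec z_i$ for the parameters, where surplus arguments are ignored and $\infty$ is used for missing ones. By~\eqref{eq:star} we get $r_i\leq_{X\oplus Z'}r_j$ for some $i<j$. Any link of $Z'$ between the inserted elements corresponds to a link in $Z[\vec z_i,\vec z_j]$. So Lemma~\ref{lem:basic} yields $a_i\leq_X^\delta a_j$ for some finite $\delta\subseteq Z[\vec z_i,\vec z_j]$. This means $a_i(\vec z_i)\leq a_j(\vec z_j)$, as required by~\eqref{eq:classes}.

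If infinitely many $t_k$ are leaves, then infinitely many lie in $X_c(X_{c^-})$ for a single colour~$c$. This is impossible, as we have $X_c\in\K_c$ and $X_{c^-}\in\K_{c^-}$. So almost all $t_k$ are blocks. We compare them in three respects.
\begin{itemize}
\item Labels are compared in~$Q$.
\item Definitions $a,b\in A$ are related if there is some link $(a,b,\delta)\in A$. This relation has no bad sequence, because there are finitely many colours and $A_c(\emptyset)$ has no bad sequence.
\item In each body, we replace the variables defined at the root by their definitions, considered as elements of~$A$. This yields $A$-instances, which have no bad sequence for $\leq_{X\oplus A}$ by~\eqref{eq:star}.
\end{itemize}
By Higman's lemma and Ramsey's theorem, we find $k<l$ such that the label, the list of definitions and the list of bodies of $t_k$ lie below those of~$t_l$. In view of Lemma~\ref{lem:basic}(a), this says that $t_k\leq_Xt_l$ holds by clause~(ii). We have reached a contradiction.
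\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:tree} and~\ref{thm:main}(a)]
The bipartite case of Theorem~\ref{thm:mbs} shows that $\T(Q)$ has no bad sequence. Constant sequences reveal that $\leq$ is reflexive on~$\T(Q)$, and transitivity is Lemma~\ref{lem:trans}.

Now fix~$n$ and consider the stratified case. Each of the classes $\K_0,\ldots,\K_n$ is defined by a formula of second order arithmetic. The proof of Theorem~\ref{thm:mbs} involves countable objects only. It goes through in $\ztwo$ with the scheme of dependent choice, which is used to select the pairs~$(Y_k,t_k)$. For $k\geq3$, strong $\Sigma^1_k$-dependent choice is conservative over $\Pi^1_k\text{-}\mathsf{CA}_0$ for $\Pi^1_4$-sentences \cite[Theorem~VII.6.20]{simpson09}. As the claim about $\T_n$ is~$\Pi^1_1$, it is provable in~$\ztwo$.
\end{proof}

\section{From proofs to bad sequences with free variables}\label{sect:herbrand}

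For this section and the next, we take $Q=\N$ and fix a primitive recursive tree~$S$ such that $\ztwo$ proves that $S$ has no infinite path. Our present aim is a bad sequence of terms with free variables, which depends on finitely many oracles.

We assume that $\ztwo$ has symbols for all primitive recursive functions. Let $\langle\cdot,\cdot\rangle$ be the Cantor pairing function, which is bijective and strictly increasing in both arguments. Its inverses are $\pi_0$ and~$\pi_1$. Finite sequences are identified with numbers via a primitive recursive bijection with $|\sigma|\leq\sigma$. We write $\bar g(l)$ for the sequence of the first $l$ values of a function~$g$. When a finite sequence is used as a function, it is extended by zeros.

\emph{Normal formulas} are built from the primitive recursive function symbols and variables for unary functions. Those of depth~$0$ are the quantifier free formulas without number variables. Those of depth $d+1$ have the form $\forall g\,\neg\varphi$ with $\varphi$ of depth~$d$. We attach a linked set to each normal formula. The intention is that its goodness expresses the truth of the formula, but no such claim will be needed.

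\begin{definition}\label{def:B}
Let $B(g)$ be a set of links from $\N$ to~$\N$ for each $g:\N\to\N$. Then $B^*$ consists of all links $(\sigma,\tau,\delta)$ from $\N$ to~$\N$ \emph{except} those where
\begin{equation*}
\sigma\sqsubset\tau\text{ and each $(i,j,\varepsilon)\in\delta$ with $i<|\sigma|$ and $j<|\tau|$ lies in $B(\tau)$}.
\end{equation*}
For a normal formula $\varphi(\vec g)$ and functions~$\vec g$, define $B_\varphi(\vec g)$ as follows. If $\varphi$ has depth~$0$, then $(i,j,\delta)$ lies in $B_\varphi(\vec g)$ unless $\varphi(\vec g)$ is false and its evaluation applies $\vec g$ only to numbers below~$i$. In addition, put $B_{\forall g\neg\varphi}(\vec g):=B_\varphi(\vec g,\cdot)^*$.
\end{definition}

By induction on the depth, using $|\sigma|\leq\sigma$, we obtain the following:
\begin{equation}\label{eq:local}
\parbox{.85\textwidth}{The links of $B_\varphi(\vec g)$ between numbers below~$l$ depend only on the first $l$ values of the functions~$\vec g$.}
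\end{equation}
For $B=B_\varphi(\vec g,\cdot)$ and any function~$g$, it follows that
\begin{equation}\label{eq:bad}
\text{the elements $\sigma_j(0,\ldots,j-1)$ with $\sigma_j=\bar g(j)$ form a bad sequence in $B^*(B(g))$}.
\end{equation}

Let $\mathcal L$ be the first order language with the primitive recursive function symbols and further unary symbols $\bar f_0,\bar f_1,\ldots$ An \emph{oracle sequence} $f=(f_0,f_1,\ldots)$ of functions determines a \emph{standard structure} for~$\mathcal L$. Note that $f_k(x)$ can be expressed by an $\mathcal L$-term. To each \emph{stage} $k\geq1$ we assign a pair $(\varphi_k,\vec\gamma_k)$. Here $\varphi_k(\vec g,g)$ is a normal formula, and $\vec\gamma_k$ is a list of $\mathcal L$-terms $\gamma(e,x)$, one for each variable in~$\vec g$, which contain $\bar f_l$ only for $l<k$. We arrange that every pair of a normal formula and a matching list of terms is assigned to some stage. Let us abbreviate
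\begin{equation*}
\act_k(e)\ :\Leftrightarrow\ f_k(\langle e,0\rangle)\neq0\qquad\text{and}\qquad w_k(e,x):=f_k(\langle e,x+1\rangle).
\end{equation*}
We read $\act_k(e)$ as the claim that $\exists g\,\varphi_k(\vec\gamma_k(e,\cdot),g)$ holds with witness $w_k(e,\cdot)$. Its negation is the claim that there is no witness. The following axioms, with $e$ universally quantified, say that $f_0$ is a path and that these claims are coherent.
\begin{enumerate}[label=(A\arabic*),start=0]
\item $\bar f_0(e)\in S$.
\item $\act_k(e)\to\varphi_k(\vec\gamma_k(e,\cdot),w_k(e,\cdot))$, if $\varphi_k$ has depth~$0$.
\item $\varphi_k(\vec\gamma_k(\pi_0e,\cdot),\gamma(\pi_1e,\cdot))\to\act_k(\pi_0e)$, if $\varphi_k$ has depth~$0$ and $\gamma$ is any $\mathcal L$-term in two variables.
\item $\neg(\act_k(e)\wedge\act_l(e))$, if $\varphi_k$ is $\forall g'\neg\varphi_l$ and $\vec\gamma_l$ is the list $\vec\gamma_k,w_k$.
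\item $\act_k(\pi_0e)\vee\act_l(e)$, if $\varphi_k$ is $\forall g'\neg\varphi_l$ and $\vec\gamma_l$ is a list of the form $\vec\gamma_k(\pi_0e,x),\gamma(\pi_1e,x)$.
\end{enumerate}

\begin{lemma}\label{lem:herbrand}
There are finitely many instances of (A0) to (A4), with closed terms for~$e$, such that every standard structure violates one of them.
\end{lemma}
\begin{proof}
Let $U$ be the set of universal $\mathcal L$-sentences that hold in all standard structures. By Herbrand's theorem, it suffices to show that $U$ and our axioms have no common model. Assume that $\mathfrak N$ is one. Let $\mathfrak F$ be the collection of all functions $\gamma(a,\cdot)$ on~$\mathfrak N$, for an $\mathcal L$-term~$\gamma$ and $a\in\mathfrak N$. It contains the constant functions. We interpret function quantifiers in~$\mathfrak F$. By induction on the depth of~$\varphi_k$, we show for all $a\in\mathfrak N$ that
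\begin{enumerate}[label=(\alph*)]
\item $\act_k(a)$ implies $\varphi_k(\vec\gamma_k(a,\cdot),w_k(a,\cdot))$,
\item $\neg\act_k(a)$ implies $\neg\varphi_k(\vec\gamma_k(a,\cdot),g)$ for all $g\in\mathfrak F$.
\end{enumerate}
For depth~$0$ these are (A1) and~(A2). Now let $\varphi_k$ have positive depth. To get~(a), pick $l$ as in~(A3). We then have $\neg\act_l(a)$, and we can conclude by~(b) for~$l$. To get~(b) for $g=\gamma(b,\cdot)$, pick $l$ as in~(A4). We then have $\act_l(\langle a,b\rangle)$, and~(a) for~$l$ provides a counterexample to $\varphi_k(\vec\gamma_k(a,\cdot),g)$.

Consider the structure for second order arithmetic that has first order part~$\mathfrak N$ and the sets $\{x\,|\,g(x)=0\}$ for $g\in\mathfrak F$. Let $\chi(x)$ be any formula with parameters from this structure. Replace set variables by function variables and number variables by expressions~$g(0)$. Then pass to a prenex form, in which dummy quantifiers ensure alternation. As parameters can be combined by pairing, we find a stage~$k$ and an $a\in\mathfrak N$ such that all $x\in\mathfrak N$ satisfy
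\begin{equation*}
\chi(x)\quad\Leftrightarrow\quad\exists g\,\varphi_k(\vec\gamma_k(\langle x,a\rangle,\cdot),g)\quad\Leftrightarrow\quad\act_k(\langle x,a\rangle).
\end{equation*}
The right side defines one of our sets, so that we have full comprehension. The same argument shows that each of our sets has the form $\{x\,|\,\act_k(\langle x,a\rangle)\}$. In a standard structure, the least $x\leq b$ outside of this set (if there is one) is a primitive recursive function of $a,b$ and $\bar f_k(\langle\langle b,a\rangle,0\rangle+1)$. So the induction axiom for the set follows from a sentence in~$U$. The remaining axioms of $\ztwo$ are universal and lie in~$U$ as well. Thus we have a model of~$\ztwo$. By~(A0), it contains an infinite path through~$S$. This contradicts the choice of~$S$.
\end{proof}

We now introduce the variables that certify the claims of the oracles.

\begin{definition}\label{def:V}
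At stage~$0$ we have variables $z_i$ of level~$0$. At a stage $k\geq1$ for which $\varphi_k$ has depth~$d$, we have variables $x^k_{e,i}$ of level~$d$ and $y^k_{e,i}$ of level $d+1$. In each case $e$ and $i$ range over~$\N$. Two variables belong to the same \emph{family} if they differ at most in the index~$i$. For an oracle sequence~$f$, the set $V(f)$ contains all links between variables from different families. Its links within families are given by
\begin{align*}
(z_i,z_j,\delta)\in V(f)\quad&:\Leftrightarrow\quad\bar f_0(i)\in S,\\
(x^k_{e,i},x^k_{e,j},\delta)\in V(f)\quad&:\Leftrightarrow\quad(i,j,\delta)\in B_{\varphi_k}(\vec\gamma_k(e,\cdot),w_k(e,\cdot)),\\
(y^k_{e,i},y^k_{e,j},\delta)\in V(f)\quad&:\Leftrightarrow\quad(i,j,\delta)\in B_{\varphi_k}(\vec\gamma_k(e,\cdot),\cdot)^*.
\end{align*}
Consider a tuple $\vec s=(s_0,\ldots,s_m)$ of sequences of the same length~$l$. We say that $z_i$ is \emph{visible} in~$\vec s$ if $i<l$. For $1\leq k\leq m$ and $\langle e,i+1\rangle<l$, we say that $x^k_{e,i}$ is visible if $s_k(\langle e,0\rangle)\neq0$, and that $y^k_{e,i}$ is visible if $s_k(\langle e,0\rangle)=0$. No other variables are visible.
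\end{definition}

The links between variables of stage at most~$m$ depend only on $f_0,\ldots,f_m$. When $m$ is understood, we write $\bar f(l)$ for $(\bar f_0(l),\ldots,\bar f_m(l))$.

\begin{definition}\label{def:refutation}
An \emph{$m$-refutation} is a primitive recursive function~$\rho$ that assigns a term to each tuple $\vec s$ as above, such that the following holds for some~$n$:
\begin{enumerate}[label=(\roman*)]
\item Each $\rho(\vec s\,)$ has labels at most~$n$ and is $n$-stratified, with the levels of free variables as in Definition~\ref{def:V}.
\item The free variables of $\rho(\vec s\,)$ are visible in~$\vec s$.
\item For each~$f$, the sequence $\rho(\bar f(0)),\rho(\bar f(1)),\ldots$ is bad for~$\leq_{V(f)}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:start}
There is an $m$-refutation for some~$m$.
\end{proposition}
\begin{proof}
Take the instances from Lemma~\ref{lem:herbrand}, and let $m$ bound all stages and all indices of symbols $\bar f_k$ that they involve. Given~$f$, consider the first instance that is violated, and let $e$ be the value of its closed term. We define a sequence of leaves $F(f,j)$ for $j\in\N$ that is bad for~$\leq_{V(f)}$.
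\begin{itemize}[leftmargin=2.7em]
\item[(A0)] Put $F(f,j):=z_e()$. There is no link from $z_e$ to itself.
\item[(A1)] Let $i$ be the least number above all those to which a function variable is applied when we evaluate the false formula $\varphi_k(\vec\gamma_k(e,\cdot),w_k(e,\cdot))$. Put $F(f,j):=x^k_{e,i}()$. Again there is no link from this variable to itself.
\item[(A2)] For $g:=\gamma(\pi_1e,\cdot)$, put $F(f,j):=y^k_{\pi_0e,\bar g(j)}()$. Since $B_{\varphi_k}(\vec\gamma_k(\pi_0e,\cdot),g)$ contains all links, \eqref{eq:local} shows that there is no link from an earlier of these variables to a later one.
\item[(A3)] For $g:=w_l(e,\cdot)$, put $F(f,j):=x^k_{e,\bar g(j)}(x^l_{e,0},\ldots,x^l_{e,j-1})$. The two families carry $B^*$ and $B(g)$ for $B=B_{\varphi_l}(\vec\gamma_l(e,\cdot),\cdot)$, so that~\eqref{eq:bad} applies.
\item[(A4)] For $g:=\gamma(\pi_1e,\cdot)$, put $F(f,j):=y^k_{\pi_0e,\bar g(j)}(y^l_{e,0},\ldots,y^l_{e,j-1})$. The two families carry $B^*$ and $B(g)$ for $B=B_{\varphi_k}(\vec\gamma_k(\pi_0e,\cdot),\cdot)$, so that~\eqref{eq:bad} applies.
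\end{itemize}
In each case the leaves respect levels. Since the instance is violated, their variables are visible in $\bar f(l')$ for all large~$l'$.

It remains to produce one term for each new value of the oracles. An $\mathcal L$-term can be evaluated in a fixed number of rounds, each of which reads an initial segment of~$f$ whose length is computed from the previous rounds. Any number of values of the same term can be computed in parallel, by reading the longest segment that is requested. So there are a number~$d$ and primitive recursive functions $G_0,\ldots,G_d$, all independent of~$f$, such that we have $F(f,j)=G_d(j,\bar f(l_d(j)))$ for
\begin{equation*}
l_0(j):=j+1\quad\text{and}\quad l_{r+1}(j):=G_r(j,\bar f(l_r(j)))\geq l_r(j).
\end{equation*}
By adding a round, we ensure that the variables of $F(f,j)$ are visible in $\bar f(l_d(j))$.

Given $\vec s=\bar f(l)$, let $(j,r)$ be the lexicographically least pair with $r\leq d$ and $l_r(j)>l$. We have $j\leq l$. The pair and the number $l_r(j)$ are determined by~$\vec s$. For $j>0$, the same holds for $t:=F(f,j-1)$, whose variables are visible in~$\vec s$. For $j=0$ we put $t:=0\langle\rangle$. Now set
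\begin{equation*}
\rho(\vec s\,):=1\big\langle\,t,\ \underline{d-r},\ \underline{l_r(j)-l}\,\big\rangle.
\end{equation*}
Compare this term with the one for some $l'>l$, whose pair is $(j',r')$. If we have $j<j'$, the first body of the earlier term is not below that of the later one. If we have $j=j'$ and $r<r'$, the same holds for the second body. Otherwise the pairs are equal, and it holds for the third body. So the sequence is bad by Lemma~\ref{lem:labels}.
\end{proof}

\section{From free variables to local definitions}\label{sect:collapse}

We now remove the oracles, starting with the last one. This is the step in which definitions with parameters are needed. The main theorem and its corollaries are derived at the end of the section.

\begin{proposition}\label{prop:collapse}
If there is an $m$-refutation with $m>0$, then there is an $(m-1)$-refutation.
\end{proposition}

Let $\rho$ be an $m$-refutation, with $n$ as in Definition~\ref{def:refutation}. We fix $f_0,\ldots,f_{m-1}$. The variables of stage below~$m$ are called \emph{external}, and $V$ denotes the set of links between them that is given by Definition~\ref{def:V}. We omit the superscript from the variables of stage~$m$, and we abbreviate $B_e(g):=B_{\varphi_m}(\vec\gamma_m(e,\cdot),g)$. The letters $r,s,t,u$ will now denote finite sequences, which we think of as initial segments of~$f_m$. Put
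\begin{equation*}
\rho_s:=\rho(\bar f_0(|s|),\ldots,\bar f_{m-1}(|s|),s)\quad\text{and}\quad s_e(i):=s(\langle e,i+1\rangle).
\end{equation*}
A variable is called visible in~$s$ if it is visible in the argument of $\rho$ in this definition. We write $s\restriction k$ for the initial segment of length~$k$, and $s\wedge t$ for the longest common initial segment of $s$ and~$t$.

For $k\leq|s|$ we define a mark $\mu_k(s)$. It is~$2$ if $k=|s|$. Otherwise it is $1$ if $s(k)=0$, and it is $0$ if $s(k)>0$. Let
\begin{equation*}
t\prec s\quad:\Leftrightarrow\quad\mu_k(t)<\mu_k(s)\text{ for }k=|s\wedge t|.
\end{equation*}
So $t$ properly extends~$s$, or it replaces a zero by a positive entry at the first difference. As for any lexicographic order, $u\prec t\prec s$ entails $u\prec s$, and $s\wedge u$ is then the shorter of $s\wedge t$ and $t\wedge u$.

Assume that $y_{e,\sigma}$ is visible in~$s$. Then $s$ claims that there is no witness for~$e$. We form a sequence $s^{e,\sigma}$ that tries out the partial witness~$\sigma$ instead. It keeps the claims about smaller numbers and withdraws all witnesses for larger ones. Its length is $\langle e,|\sigma|\rangle+1$, and its entries are
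\begin{equation*}
s^{e,\sigma}(\langle e',i\rangle):=\begin{cases}
s(\langle e',i\rangle)&\text{if }e'<e,\\
1&\text{if $e'=e$ and $i=0$},\\
\sigma(i-1)&\text{if $e'=e$ and $i>0$},\\
0&\text{if }e'>e.
\end{cases}
\end{equation*}
The following facts hold because the pairing function is increasing.
\begin{enumerate}[label=(F\arabic*)]
\item We have $|s^{e,\sigma}|\leq\langle e,\sigma+1\rangle<|s|$. The two sequences first differ at position $\langle e,0\rangle$, and we have $s^{e,\sigma}\prec s$.
\item The $x$-variables of stage~$m$ that are visible in $u=s^{e,\sigma}$ are the $x_{e,i}$ with $i<|\sigma|$ and some $x_{e',i}$ with $e'<e$. The latter are also visible in~$s$. On their indices, $B_{e'}(u_{e'})$ and $B_{e'}(s_{e'})$ have the same links, by~\eqref{eq:local}. We also have $u_e=\sigma$.
\item If $y_{e,\sigma}$ is visible in $r=s\wedge t$, then we have $s^{e,\sigma}=r^{e,\sigma}=t^{e,\sigma}$. If $y_{e,\tau}$ is visible in~$t$ and we have $\sigma\sqsubset\tau$, then we get $t^{e,\sigma}\sqsubset t^{e,\tau}$.
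\end{enumerate}

By recursion on $|s|$, which is justified by~(F1), we define a block $h(s)$ with label~$n+2$. For each $y_{e,\sigma}$ that is visible in~$s$ (in some fixed order), it has the definition
\begin{equation*}
y_{e,\sigma}:=\lambda x_{e,0}\ldots x_{e,|\sigma|-1}.\,h(s^{e,\sigma}).
\end{equation*}
Its bodies are the terms $E_0(s),\ldots,E_{|s|}(s)$ given by
\begin{equation*}
E_k(s):=(n+1)\big\langle\,\rho_{s\restriction k},\ \underline{\mu_k(s)}\,\big\rangle.
\end{equation*}
Using~(F2), we see by induction that the free variables of $h(s)$ are visible in~$s$, and that each is external or of the form~$x_{e,i}$. The definitions respect levels.

\begin{lemma}\label{lem:key}
Assume $t\prec s$. Let $M$ be a set of links with the following properties:
\begin{enumerate}[label=(\alph*)]
\item Each link of $M$ between external variables lies in~$V$.
\item If $x_{e,i}$ is visible in $s\wedge t$ and $x_{e,j}$ is visible in~$t$, then $(x_{e,i},x_{e,j},\delta)\in M$ entails $(i,j,\delta)\in B_e(t_e)$.
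\end{enumerate}
Then we have $h(s)\not\leq_Mh(t)$.
\end{lemma}
\begin{proof}
We argue by induction on~$|t|$. By Lemma~\ref{lem:basic}(a), we may always restrict sets of links to the external and the visible $x$-variables on either side. Note that~(a) is preserved when we pass from $M$ to $M\oplus P$. Put $r:=s\wedge t$ and assume $h(s)\leq_Mh(t)$.

First suppose that this holds by clause~(iii). The child in question is no body, as the bodies have labels below $n+2$. So we have $h(s)\leq_{M\oplus\emptyset}h(u)$ for some $u=t^{e,\tau}$. From $u\prec t\prec s$ we learn that $u\prec s$ holds, and that $s\wedge u$ is an initial segment of~$r$ of length at most $\langle e,0\rangle$. Hence any $x_{e',i}$ that is visible in $s\wedge u$ is visible in~$r$ and has $e'<e$. By~(F2), any $x_{e',j}$ that is visible in~$u$ is then visible in~$t$, and it is no parameter of the definition. So the links between these two variables come from~$M$. Their indices form links of $B_{e'}(t_{e'})$ and hence of $B_{e'}(u_{e'})$. This shows that~(b) holds for $s,u$ and $M\oplus\emptyset$, against the induction hypothesis.

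So clause~(ii) applies. Let $P$ be the set of links between definitions from that clause. We claim the following, for $y_{e,\sigma}$ visible in~$r$ and $y_{e,\tau}$ visible in~$t$:
\begin{equation}\label{eq:y-links}
(y_{e,\sigma},y_{e,\tau},\delta)\in M\oplus P\quad\Rightarrow\quad(\sigma,\tau,\delta)\in B_e^*.
\end{equation}
The left side means $h(u)\leq_{M\oplus\delta}h(u')$ for $u:=s^{e,\sigma}$ and $u':=t^{e,\tau}$. Assume that the right side fails. Then we have $\sigma\sqsubset\tau$, and each $(i,j,\varepsilon)\in\delta$ with $i<|\sigma|$ and $j<|\tau|$ lies in~$B_e(\tau)$. By~(F3) we get $u=r^{e,\sigma}\sqsubset u'$, so that we have $u'\prec u$ and $u\wedge u'=u$. Let us check~(b) for $u,u'$ and $M\oplus\delta$. For the family with index~$e$, it is the stated property of~$\delta$, since we have $u'_e=\tau$. For $e'<e$, a variable $x_{e',i}$ that is visible in~$u$ is visible in~$r$, and a variable $x_{e',j}$ that is visible in~$u'$ is visible in~$t$. So here the condition follows from~(b) for~$M$ and from~(F2). There are no other families to consider. As we have $|u'|<|t|$, the induction hypothesis yields a contradiction. This proves~\eqref{eq:y-links}.

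Now let $k:=|r|$. Since the map on bodies is strictly increasing, we get $E_k(s)\leq_{M\oplus P}E_{k'}(t)$ for some $k'\geq k$. By Lemma~\ref{lem:labels}, this yields
\begin{equation*}
\rho_r\leq_{M\oplus P}\rho_{t\restriction k'}\quad\text{and}\quad\mu_k(s)\leq\mu_{k'}(t).
\end{equation*}
Extend $f_0,\ldots,f_{m-1}$ to an oracle sequence~$f$ with $f_m=t$. Every link of $M\oplus P$ from a variable visible in~$r$ to a variable visible in~$t$ lies in~$V(f)$. Indeed, this is trivial for different families, and within families it holds by (a), (b) and~\eqref{eq:y-links}. So Lemma~\ref{lem:basic} gives $\rho_{t\restriction k}\leq_{V(f)}\rho_{t\restriction k'}$. As $\rho$ is a refutation, we must have $k'=k$. But then we get $\mu_k(s)\leq\mu_k(t)$, which contradicts $t\prec s$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:collapse}]
Let $0^l$ be the sequence of $l$ zeros. The term $h(0^l)$ depends only on $\bar f_0(l),\ldots,\bar f_{m-1}(l)$, so that we can put
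\begin{equation*}
\rho'(\bar f_0(l),\ldots,\bar f_{m-1}(l)):=h(0^l).
\end{equation*}
This function is primitive recursive, as $h$ is defined by recursion on the length with substitution in the parameters. Labels and levels are bounded. No $x$-variable of stage~$m$ is visible in~$0^l$, so all free variables of $h(0^l)$ are external and visible. For $l<l'$ we have $0^{l'}\prec0^l$. Hence Lemma~\ref{lem:key} yields $h(0^l)\not\leq_Vh(0^{l'})$.
\end{proof}

We can now complete the proof of our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
Propositions~\ref{prop:start} and~\ref{prop:collapse} provide a $0$-refutation~$\rho_0$, say with bound~$n$. The free variables of $\rho_0(\sigma)$ are among the $z_i$ with $i<|\sigma|$. For $\sigma\in S$ we put
\begin{equation*}
\rho(\sigma):=(n+1)[\,z_0:=0\langle\rangle,\ldots,z_{|\sigma|-1}:=0\langle\rangle\mid\rho_0(\sigma)\,]\in\T_{n+1}.
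\end{equation*}
Assume that we have $\sigma\sqsubset\tau\in S$ and $\rho(\sigma)\leq\rho(\tau)$. By Lemma~\ref{lem:labels}(a), the inequality holds by clause~(ii). So we get $\rho_0(\sigma)\leq_M\rho_0(\tau)$ for some set~$M$ of links between variables $z_i$ with $i<|\tau|$. For $f_0=\tau$, the set $V(f)$ contains all such links. We thus obtain $\rho_0(\sigma)\leq_{V(f)}\rho_0(\tau)$, which contradicts Definition~\ref{def:refutation}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ordinal}]
Given a primitive recursive well order that is provably well founded in~$\ztwo$, let $S$ be its tree of descending sequences. The rank of $S$ equals the order type. For $\rho$ as in Theorem~\ref{thm:main}(b), the map $\sigma\mapsto(\rho(\sigma\restriction1),\ldots,\rho(\sigma))$ sends $S$ into the tree of bad sequences in~$\T_n$ and preserves proper extensions. So the order type is at most~$o(\T_n)$.

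Conversely, let $S_n$ be the tree of all sequences $t_0,\ldots,t_{l-1}$ in $\T_n$ such that no inequality $t_i\leq t_j$ with $i<j$ has a derivation with code below~$l$. This tree is primitive recursive and contains all finite bad sequences. Its infinite paths are bad. By Theorem~\ref{thm:main}(a), the Kleene-Brouwer order on~$S_n$ is provably well founded in~$\ztwo$. Its order type is at least~$o(\T_n)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unprov}]
Statement~(i) holds by Theorem~\ref{thm:tree}. It implies~(ii) by K\H{o}nig's lemma, provably in~$\ztwo$. So it suffices to show that~(ii) is unprovable.

Assume that $\ztwo$ proves~(ii). As $\leq$ is $\Sigma^0_1$, there is a computable function~$F$, provably total in~$\ztwo$, such that $K=F(c)$ is as required. Let $A$ be the Ackermann function. Fix an algorithm for $x\mapsto F(A(x))$ whose running time is at least its output. Let $S$ consist of the empty sequence and all sequences $x^\frown0^j$ such that the algorithm on input~$x$ runs for at least $j$ steps. Then $\ztwo$ proves that $S$ has no infinite path. By Theorem~\ref{thm:main}(b), each~$x$ gives rise to a bad sequence of terms
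\begin{equation*}
r_j:=\rho(x^\frown0^j)\in\T_n\quad\text{for}\quad j\leq F(A(x)).
\end{equation*}
We have $\|r_j\|\leq p(x+j)$ for some primitive recursive~$p$ that does not depend on~$x$.

We slow this sequence down by a standard device. Put $H_1(c):=2c+1$, and let $H_{d+1}(c)$ be the result of applying $H_d$ to~$c$ exactly $c+1$ times. For each $d\geq1$ and each~$c$, there is a lexicographically decreasing sequence in $\N^d$ of length $H_d(c)-c$ whose $i$-th member has entries at most $c+i$. For $d=1$ take $c,\ldots,0$. For $d+1$, let the first entry count down from~$c$, and for each of its values run through the sequence in $\N^d$ for the current bound. As the $H_d$ form the fast growing hierarchy, we can fix a~$d$ with $H_d(c)-c\geq\max\{1,p(c+1)\}$ for all $c\geq1$.

Let $x\geq1$. For $j=0,\ldots,F(A(x))$ in turn, list the terms
\begin{equation*}
(n+1)\big\langle\,r_j,\ \underline{v_1},\ldots,\underline{v_d}\,\big\rangle,
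\end{equation*}
where $(v_1,\ldots,v_d)$ runs through the sequence for $c=x+j$. By Lemma~\ref{lem:labels}, this yields a bad sequence $t_0,t_1,\ldots$ in $\T(\N)$ with more than $F(A(x))$ members. If $t_i$ involves~$r_j$, then its numerals have values at most $x+i$. If we also have $j>0$, then the terms listed for $j-1$ ensure $i\geq p(x+j)\geq\|r_j\|$. Hence we get $\|t_i\|\leq q(x)\cdot(i+1)$ for a primitive recursive function~$q$. For large~$x$ we have $q(x)\leq A(x)$, which contradicts the choice of~$F$.
\end{proof}

\end{document}
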